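# Singular integrals and harmonic measure on intrinsic Lipschitz graphs in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Riesz transform of the sub-Laplacian is $L^2$-bounded on every intrinsic Lipschitz graph of codimension one in a Heisenberg group of dimension at least five. More generally, a Carnot group has this property if and only if the three-dimensional Heisenberg group is not one of its quotients. In such groups we obtain the same bound for all smooth, homogeneous, horizontally odd kernels. We also prove the analogue of Dahlberg's theorem that harmonic measure is an $A_\infty$ weight. The proofs rest on a cancellation of commutators, of the kind used by W. Wang for the quaternionic Monge–Ampère operator on the Heisenberg group.

## 1. Introduction

On a Lipschitz graph in Euclidean space, the Riesz transform is $L^2$-bounded by the theorem of Coifman, McIntosh and Meyer [CMM], and harmonic measure is an $A_\infty$ weight by the theorem of Dahlberg [D]. In the Heisenberg group $\mathscr H^n$ of dimension $2n+1$, the corresponding surfaces are the intrinsic Lipschitz graphs (cf. [FS], [NY] and references therein). The question whether the Riesz transform is bounded on them arises from the removability problem for Lipschitz harmonic functions (cf. [CFO], [FO], [CLY2]).

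In $\mathscr H^1$, boundedness was proved by Chousionis, Fässler and Orponen [CFO] for graphs of compactly supported $C^{1,\alpha}$ functions, and by Fässler and Orponen [FO] under a Dini condition on the vertical oscillation. Chousionis, Li and Young [CLY2] then found an intrinsic Lipschitz graph in $\mathscr H^1$ on which it fails. For $n\ge2$ they proved the strong geometric lemma [CLY1], but to our knowledge the boundedness question has remained open. Dahlberg's theorem has been extended to classes of smooth domains [CGN] and to vertically invariant graphs in $\mathscr H^1$ [OV]. We know of no version for general intrinsic Lipschitz graphs.

Several Euclidean proofs use the fact that $M\nabla v$ is divergence free for every constant skew symmetric matrix $M$. For horizontal vector fields we have instead
$$\operatorname{div}(M\nabla v)=\sum_{k<l}M_{kl}[X_k,X_l]v.\tag{1.1}$$
This is the error term that requires the extra hypothesis in [FO].

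The same difficulty occurs in pluripotential theory. Wang [W] overcame it on $\mathscr H^{2n}$ with quaternionic operators $d_0,d_1$ satisfying $d_0^2=d_1^2=0$ and $d_0d_1=-d_1d_0$. These identities say that (1.1) vanishes for a large family of matrices, the basic case being $[X_1,X_2]-[X_3,X_4]=0$. They allowed him to integrate by parts without vertical errors. On $\mathscr H^2$ his matrices are multiplications by imaginary quaternions, so they carry a given nonzero vector to every vector orthogonal to it. We use this property to integrate by parts in every direction tangent to a hypersurface.

Let $\mathbb G$ be a Carnot group with Lie algebra $\mathfrak g_1\oplus\mathfrak g_2\oplus\cdots$, dilations $\delta_r$ and homogeneous dimension $Q\ge3$. Let $X_1,\dots,X_m$ be an orthonormal basis of $\mathfrak g_1$, viewed as left invariant fields, and let $x=(x_1,\dots,x_m)$ be the horizontal exponential coordinates. Write
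$$\nabla=(X_1,\dots,X_m),\qquad \operatorname{div}F=\sum X_jF_j,\qquad \triangle_b=\sum X_j^2 .$$
Let $\Gamma$ be the homogeneous fundamental solution of $\triangle_b$, let $d$ be the Carnot–Carathéodory distance, and put $\|p\|=d(0,p)$. The relevant condition on $\mathbb G$ is
$$[\mathfrak p,\mathfrak p]=\mathfrak g_2\quad\text{for every hyperplane }\mathfrak p\subset\mathfrak g_1.\tag{1.2}$$
Such groups are called *hypergenerated* in [LNPV]. They include $\mathscr H^n$ for $n\ge2$, all other H-type groups except $\mathscr H^1$, and all complex Carnot groups, of any step.

Put $p^s=p\exp(sX_1)$, and call $\{p^s:s\in\mathbb R\}$ a *line*. A set $\Sigma$ is an *intrinsic Lipschitz graph* if, for some choice of the basis and some $\lambda\in(0,1)$, it meets every line and
$$|x_1(p)-x_1(q)|\le\lambda\, d(p,q),\qquad p,q\in\Sigma.\tag{1.3}$$
This is the usual cone condition, in the form used in [NY]. Each line meets $\Sigma$ exactly once. Set $\Omega=\{q^s:q\in\Sigma,\ s>0\}$, and let $\mu$ be the measure on $\Sigma$ determined by
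$$\int_{\mathbb G}F\,dp=\int_\Sigma\int_{\mathbb R}F(q^s)\,ds\,d\mu(q).\tag{1.4}$$
It is comparable to $(Q-1)$-dimensional Hausdorff measure on $\Sigma$.

Let $\iota$ be the automorphism acting by $(-1)^k$ on $\mathfrak g_k$. A real kernel $K\in C^\infty(\mathbb G\setminus\{0\})$ is *admissible* if it is homogeneous of degree $1-Q$ and $K\circ\iota=-K$. The *Riesz kernels* $X_j\Gamma$ are admissible because $\Gamma\circ\iota=\Gamma$. Define
$$T_\varepsilon f(p)=\int_{d(p,q)>\varepsilon}K(q^{-1}p)f(q)\,d\mu(q).$$

**Theorem 1.1.** *The following are equivalent.*

*(i) $\mathbb G$ satisfies (1.2). Equivalently, $\mathscr H^1$ is not a quotient of $\mathbb G$ by a homogeneous normal subgroup.*

*(ii) For every intrinsic Lipschitz graph and every admissible kernel, $\sup_{\varepsilon>0}\|T_\varepsilon\|_{L^2(\mu)\to L^2(\mu)}<\infty$.*

*(iii) The same holds for the Riesz kernels.*

*In this case the bound depends on $\Sigma$ only through $\lambda$ and the basis.*

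We write $\operatorname{avg}$ for a mean value, and $LB$ for the ball concentric with $B$ of $L$ times its radius.

**Theorem 1.2.** *Assume (1.2). There are positive constants $L,\varepsilon_0,C$, depending only on $\mathbb G$, the basis and $\lambda$, with the following property. Let $B$ be a ball centered on $\Sigma$. Let $G$ be continuous on $LB$, positive and harmonic on $LB\cap\Omega$, and zero on $LB\setminus\Omega$. Then on $B$ the measure $\omega=\triangle_bG$ equals $k\mu$, where $k>0$ almost everywhere and*
$$\Big(\operatorname{avg}_{B\cap\Sigma}k^{1+\varepsilon_0}\Big)^{1/(1+\varepsilon_0)}\le C\operatorname{avg}_{B\cap\Sigma}k .$$

Every point of $\Sigma$ is regular for the Dirichlet problem, by the exterior cone condition. So the theorem applies to the Green function of $\Omega$, for which $\omega$ is harmonic measure. In particular, harmonic measure and surface measure are mutually absolutely continuous.

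Call $a\in\mathbb R^m$ a *slope* if $a_1=1$. Let $\mathcal A$ be the set of functions $\ell=a\cdot x+\text{const}$ with $a$ a slope. Both theorems use the following strong geometric lemma. For $\mathscr H^n$, $n\geq 2$, it is due to [CLY1], with a different proof.

**Theorem 1.3.** *Assume (1.2), and put $\beta(q,r)^2=\inf_{\ell\in\mathcal A}r^{-Q-1}\int_{B(q,r)}\ell^2\,d\mu$. Then*
$$\int_0^R\int_{B(q_0,R)}\beta(q,r)^2\,d\mu(q)\frac{dr}r\le CR^{Q-1},\qquad q_0\in\Sigma,\ R>0.$$

Wang's cancellation enters in the following form.

**Proposition 1.1.** *Assume (1.2). For each slope $a$ and each $j=2,\dots,m$ there is a skew symmetric matrix $M_j(a)$, depending smoothly on $a$, such that*
$$M_j(a)a=e_j-a_je_1,\qquad \operatorname{div}(M_j(a)\nabla v)=0\quad\text{for all smooth }v.\tag{1.5}$$

We also borrow several Euclidean ideas. The passage from square functions to boundary estimates follows [CJS] and [KP]. The coefficients $\alpha$ of Section 4 are modelled on [T]. The logarithm of the ratio of a Green function to a smooth distance was used in [FLM].

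Section 2 collects elementary facts about graphs. In Section 3 we prove Proposition 1.1 and attach a Cauchy–Riemann type system to each admissible kernel. Section 4 contains the proof of Theorem 1.3 and two Stokes-type formulas. Theorems 1.1 and 1.2 are proved in Sections 5 and 6.

## 2. Intrinsic Lipschitz graphs

### 2.1. The height function and the surface measure

Constants $c,C$ depend only on $\mathbb G$, the basis, $\lambda$ and, where one is present, the kernel. If $p=q^s$ with $q\in\Sigma$, write $\pi(p)=q$ and $h(p)=s$. Put $\varrho(p)=\operatorname{dist}(p,\Sigma)$.

Let $W$ be the subgroup $\{x_1=0\}$. The map $(w,s)\mapsto w^s$ carries $dw\,ds$ to $dp$. Thus $\mu$ is the image of $dw$ under $\pi$.

**Proposition 2.1.** *(1) The function $h$ is continuous, $c|h|\le\varrho\le|h|$, and*
$$d(p,\pi(z))\le C\big(d(p,z)+\varrho(p)\big),\qquad p,z\in\mathbb G.\tag{2.1}$$

*(2) $\mu(B(q,r))\approx r^{Q-1}$ for $q\in\Sigma$ and $r>0$.*

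*(3) In the sense of distributions, $X_j1_\Omega=b_j\mu$, where $b_1=1$ and $|b|\le C$.*

*Proof.* (1) For $q,y\in\Sigma$, (1.3) gives
$$|s|-d(q^s,y)\le|x_1(y)-x_1(q)|\le\lambda\big(|s|+d(q^s,y)\big).$$
Hence $\frac{1-\lambda}{1+\lambda}|h|\le\varrho\le|h|$. So $h$ is continuous at points of $\Sigma$. Since $h(z^s)=h(z)+s$, it is continuous everywhere. Also $d(p,\pi(z))\le d(p,z)+C\varrho(z)$, which gives (2.1).

(2) By (1), the set $\{y^s:y\in\Sigma\cap B(q,r),\ |s|<r\}$ lies between $B(q,cr)$ and $B(q,2r)$. Its volume is $2r\mu(B(q,r))$.

(3) Formula (1.4) gives $X_11_\Omega=\mu$. Let $v$ be a unit vector with $v_1>\lambda$, and put $X_v=\sum v_jX_j$. By (1.3), $q\exp(sX_v)\notin\Sigma$ when $q\in\Sigma$ and $s\ne0$. Deforming $v$ to $e_1$ shows that $h$ has the sign of $s$ at this point. Thus $1_\Omega$ is nondecreasing on each integral curve of $X_v$, and $X_v1_\Omega\ge0$. It follows that $\mu\pm cX_j1_\Omega\ge0$. ∎

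### 2.2. Affine functions and averages

For $\ell\in\mathcal A$ we have $\ell(z)-h(z)=\ell(\pi(z))$. By (1.4) and Proposition 2.1,
$$\operatorname{avg}_{B(p,r)}|\ell-h|\le Cr^{1-Q}\int_{B(p,Cr)}|\ell|\,d\mu\qquad\text{if } r\ge\varrho(p)/2.\tag{2.2}$$
If $l$ is any affine function of $x$, its mean over $B(p,r)$ is $l(p)$, because $\iota$ is an isometry. Equivalence of norms in finite dimensions gives
$$|l(p)|+r|\nabla l|\le C\operatorname{avg}_{B(p,r)}|l|.\tag{2.3}$$

For a slope $a$, let $\mathcal R_ag(t)$ be the integral of $g$ over $\{a\cdot x=t\}$ with respect to Lebesgue measure in the exponential coordinates other than $x_1$. It is the density of the image of $g\,dp$ under $a\cdot x$. So (1.4) gives
$$\mathcal R_ag(t)=\int_\Sigma g\big(q^{\,t-a\cdot x(q)}\big)\,d\mu(q).\tag{2.4}$$

Fix $0\le\phi\in C_0^\infty(W\cap B(0,1))$ with $\int\phi=1$ and $\phi\circ\iota=\phi$. Extend it to $\mathbb G$ so that it is constant on lines. Set
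$$\phi_{q,r}(z)=r^{1-Q}\phi\big(\delta_{1/r}(q^{-1}z)\big),\qquad S_rf(q)=\int\phi_{q,r}f\,d\mu .$$
For $q\in\Sigma$, the restriction of $\phi_{q,r}$ to $\Sigma$ vanishes outside $B(q,Cr)$, by (2.1). If $F$ is constant on lines, then $\int F\,d\mu=\int_WF(qw)\,dw$ by (2.4). Therefore
$$S_r1=1,\qquad S_rx_j=x_j\quad(j\ge2).\tag{2.5}$$

## 3. Tangential vector fields and conjugate kernels

### 3.1. Cancellation of commutators

**Proposition 3.1.** *Condition (1.2) fails if and only if $\mathscr H^1$ is a quotient of $\mathbb G$ by a homogeneous normal subgroup. If it holds, every hyperplane $\mathfrak p\subset\mathfrak g_1$ generates the Lie algebra $\mathfrak p\oplus\mathfrak g_2\oplus\mathfrak g_3\oplus\cdots$.*

*Proof.* Suppose that $0\ne\xi\in\mathfrak g_2^*$ vanishes on $[\mathfrak p,\mathfrak p]$. The nonzero form $\xi([\cdot,\cdot])$ on $\mathfrak g_1$ vanishes on a hyperplane, so it has rank two. Let $\mathfrak r$ be its radical. The quotient by the ideal $\mathfrak r\oplus\ker\xi\oplus\mathfrak g_3\oplus\cdots$ is the Lie algebra of $\mathscr H^1$. Conversely, given such a quotient, the preimage in $\mathfrak g_1$ of a one-dimensional horizontal subspace violates (1.2).

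Now assume (1.2). Put $\mathfrak p_1=\mathfrak p$ and $\mathfrak p_{k+1}=[\mathfrak p,\mathfrak p_k]$, so that $\mathfrak p_2=\mathfrak g_2$. If $\mathfrak p_k=\mathfrak g_k$ for some $k\ge2$, the Jacobi identity gives
$$\mathfrak g_{k+1}=[\mathfrak g_1,[\mathfrak p,\mathfrak p_{k-1}]]\subset[\mathfrak p,\mathfrak g_k]+[[\mathfrak p,\mathfrak p],\mathfrak p_{k-1}]\subset\mathfrak p_{k+1}.\qquad∎$$

In the examples listed after (1.2), all the forms $\xi([\cdot,\cdot])$ with $\xi\neq0$ have rank at least four, so (1.2) holds.

We assume (1.2) from now on, except in Subsection 5.3. For a slope $a$ and $j\ge2$, put
$$\tau_j=e_j-a_je_1,\qquad Y_j^a=X_j-a_jX_1 .$$
The fields $Y_j^a$ span a hyperplane of $\mathfrak g_1$ and are tangent to the level sets of $a\cdot x$. A smooth family of surjective linear maps has a smooth family of right inverses. Hence each element of $\mathfrak g_k$, $k\ge2$, is a combination of brackets of length $k$ of the $Y_j^a$, with coefficients smooth in $a$.

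*Proof of Proposition 1.1.* Write $v\wedge w=vw^t-wv^t$. Then
$$(v\wedge w)a=(w\cdot a)v-(v\cdot a)w,\qquad \operatorname{div}((v\wedge w)\nabla)=[X_v,X_w].$$
Choose smooth coefficients with $[X_j,X_1]=\sum_{k,l\ge2}c^j_{kl}(a)[Y_k^a,Y_l^a]$, and set
$$M_j(a)=e_j\wedge e_1-\sum_{k,l\ge2}c^j_{kl}(a)\,\tau_k\wedge\tau_l .$$
Both identities in (1.5) follow, since $\tau_k\cdot a=0$. ∎

On $\mathscr H^n$ with its standard basis, only $j=2$ needs a correction. The identity used there is $[X_1,X_2]-[Y_3^a,Y_4^a]=0$.

### 3.2. The tangential divergence equation

In a *smooth family* of test functions, we require the supports to be bounded locally uniformly in the parameters.

**Lemma 3.1.** *If $g\in C_0^\infty(\mathbb G)$ and $\mathcal R_ag=0$, then $g=\sum_{j\ge2}Y_j^ag_j$ with $g_j\in C_0^\infty(\mathbb G)$. If $(a,g)$ varies in a smooth family, the $g_j$ can be chosen to do so too.*

*Proof.* Use the coordinates $y$ obtained from exponential coordinates by replacing $x_1$ with $y_1=a\cdot x$. The integral of $g$ over each level set of $y_1$ is zero. Integrating in one variable at a time, as in the Poincaré lemma with compact supports, we get $g=\sum_{i\ge2}\partial_{y_i}f_i$ with $f_i\in C_0^\infty$.

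Let $\{Z_k\}$ consist of the $Y_j^a$ and a basis of $\mathfrak g_2\oplus\mathfrak g_3\oplus\cdots$. This is a frame of the level sets, so $\partial_{y_i}=\sum_k c_{ik}Z_k$ for $i\geq2$, with smooth coefficients. All these fields are divergence free. Taking formal adjoints gives $\partial_{y_i}f=\sum_kZ_k(c_{ik}f)$.

Finally, express each $Z_k$ through brackets of the $Y_j^a$ and expand the brackets. Each step preserves smooth dependence on parameters. ∎

### 3.3. Conjugate kernels

**Proposition 3.2.** *For each admissible $K$ there are admissible kernels $K_j^a$, jointly smooth in the point and the slope $a$, such that*
$$X_1K=\sum_{j\ge2}Y_j^aK_j^a\quad\text{on }\mathbb G\setminus\{0\}.\tag{3.1}$$
*Moreover, $\mathcal R_a(X_iK)(t)=0$ for all $i$ and all $t\ne0$.*

*Proof.* For $g\in C_0^\infty(\mathbb G)$ and $k>0$, put
$$I_kg(p)=\int_0^\infty r^kg(\delta_rp)\frac{dr}r,\qquad \mathcal Eg(p)=\frac d{dr}\Big|_{r=1}r^Qg(\delta_rp).$$
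The function $I_kg$ is smooth away from $0$ and homogeneous of degree $-k$. Directly from the definitions,
$$X_iI_{Q-1}=I_QX_i,\qquad I_Q\mathcal E=0,\qquad\mathcal R_a(X_ig)=a_i(\mathcal R_ag)',\qquad\mathcal R_a(\mathcal Eg)=(t\,\mathcal R_ag)'.$$

Multiplying $K$ by a suitably normalized annular cutoff in a smooth $\iota$-invariant homogeneous norm, we obtain $\psi\in C_0^\infty$ with $K=I_{Q-1}\psi$ and $\psi\circ\iota=-\psi$. Then $\mathcal R_a\psi$ is odd. So $\mathcal R_a\psi(t)=tf_a(t)$ for a smooth family $f_a\in C_0^\infty(\mathbb R)$.

The test function $\chi_a=f_a(a\cdot x)\phi$ satisfies $\mathcal R_a\chi_a=f_a$ by (2.4). Hence $\mathcal R_a(X_1\psi-\mathcal E\chi_a)=0$, and Lemma 3.1 gives
$$X_1\psi-\mathcal E\chi_a=\sum_{j\geq2} Y_j^ag_j^a .$$
Applying $I_Q$ gives (3.1) with $K_j^a=I_{Q-1}g_j^a$. The left side of (3.1) is even under $\iota$, and horizontal derivatives reverse parity. So we may replace each $K_j^a$ by its odd part.

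For the last assertion, let $K'$ be any admissible kernel. Let $\theta_R$ be a standard cutoff equal to one on $B(0,R)$. Since $Y_j^a$ is tangential and divergence free, $\mathcal R_a(Y_j^a(\theta_RK'))(t)=0$ for $t\neq0$. The term in which $\theta_R$ is differentiated is $O(1/R)$. Thus $\mathcal R_a(Y_j^aK')(t)=0$. Now use (3.1) and $X_j=Y_j^a+a_jX_1$. ∎

## 4. Carleson estimates and Stokes-type formulas

### 4.1. The strong geometric lemma

For $q\in\Sigma$, let $\mathcal K(q,r)$ be the set of functions $k$ on $\Sigma$ that vanish outside $B(q,r)$ and satisfy
$$|k|\le r^{1-Q},\qquad\operatorname{Lip}k\le r^{-Q},\qquad\int k\,d\mu=0 .$$
With $b$ as in Proposition 2.1, put $\gamma(q,r)=\sup_{k\in\mathcal K(q,r)}|\int kb\,d\mu|$. The next lemma is a form of Wilson's intrinsic square function estimate [Wi].

**Lemma 4.1.** *We have $\int_0^R\int_{B(q_0,R)}\gamma(q,r)^2\,d\mu\,\frac{dr}r\le CR^{Q-1}$.*

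*Proof.* The sets $\mathcal K(q,r)$ are compact, and we choose maximizers $k_{q,r}$ measurably. For $r'\le r$, the cancellation of $k_{q',r'}$ gives
$$\Big|\int k_{q,r}k_{q',r'}\,d\mu\Big|\le Cr'r^{-Q}\,1_{\{d(q,q')<2r\}}.$$
By Schur's test, this Gram kernel is bounded on $L^2(d\mu\,dr/r)$. Hence $f\mapsto\int k_{q,r}f\,d\mu$ is bounded from $L^2(\mu)$ to that space. Apply this to $f=b_j1_{B(q_0,2R)}$. ∎

*Proof of Theorem 1.3.* Let $q,y\in\Sigma$ with $d(q,y)\le r$, and let $r/2\le r'\le r$. Let $\ell\in\mathcal A$ have slope $a=S_rb(q)$. We claim that, for a fixed large $N$,
$$|S_r\ell(q)-S_{r'}\ell(y)|\le Cr\,\gamma(q,Nr).\tag{4.1}$$

By translation, dilation and (2.5), we may assume $q=0$, $r=1$ and $\ell=a\cdot x$. Note that $|a|\le C$. The function $\psi=\phi_{0,1}-\phi_{y,r'}$ is constant on lines, so
$$\int\psi\ell\,d\mu=\int\psi\,(1_{\{\ell>0\}}-1_\Omega)\,dp .$$
We have $|\ell|\le C$ wherever the last integrand is nonzero. So there we may replace $\psi$ by $g=\psi\,\vartheta(\ell)$, where $\vartheta\in C_0^\infty(\mathbb R)$ is a fixed function equal to one on $[-C,C]$.

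The function $g$ has compact support, and $\mathcal R_ag=0$ by (2.4) and (2.5). Write $g=\sum Y_j^ag_j$ by Lemma 3.1. The parameters $(a,y,r')$ lie in a fixed compact set. Hence the $g_j$ are uniformly bounded, uniformly Lipschitz, and supported in a fixed ball. Since $\int_{\{\ell>0\}}g=0$, Proposition 2.1(3) gives
$$\int\psi\ell\,d\mu=-\int_\Omega g=\sum_j\int g_j(b_j-a_j)\,d\mu=\sum_j\int\Big(g_j-\phi_{0,1}\int g_j\,d\mu\Big)b_j\,d\mu .$$
Each function in parentheses is a bounded multiple of an element of $\mathcal K(0,N)$. This proves (4.1).

Now normalize $\ell$ by $S_r\ell(q)=0$. Then $|S_r\ell(y)|\le Cr\gamma(q,Nr)$. By (2.5), the difference $S_s\ell(y)-S_{s/2}\ell(y)$ is the same for all $\ell\in\mathcal A$. So (4.1) bounds its absolute value by $Cs\gamma(y,Ns)$. Since $S_s\ell(y)\to\ell(y)$ as $s\to0$, we obtain
$$|\ell(y)|\le Cr\Big(\gamma(q,Nr)+\sum_{k\ge0}2^{-k}\gamma(y,2^{-k}Nr)\Big),\qquad y\in\Sigma\cap B(q,r).$$
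Square this and average over $y$. The theorem follows from the Cauchy–Schwarz inequality, Fubini's theorem and Lemma 4.1. ∎

### 4.2. A regularized height

For $p\in\Omega$, define
$$\alpha(p,\ell)=\int_\Sigma\frac{\varrho(p)\,|\ell(q)|}{d(p,q)^{Q+1}}\,d\mu(q),\qquad\alpha(p)=\inf_{\ell\in\mathcal A}\alpha(p,\ell).$$
Taking $\ell=x_1-x_1(p)$ shows that $\alpha\le C$. Also $\alpha(z,\ell)\approx\alpha(p,\ell)$ when $d(z,p)\le\varrho(p)/2$. By (2.2),
$$\operatorname{avg}_{B(p,\varrho(p)/2)}|\ell-h|\le C\varrho(p)\,\alpha(p,\ell).\tag{4.2}$$
By (2.2) and (2.3), the infima defining $\alpha$ and $\beta$ are attained.

**Proposition 4.1.** *(1) For $q_0\in\Sigma$ and $R>0$,*
$$\int_{\Omega\cap B(q_0,R)}\frac{\alpha^2}{\varrho}\,dp\le CR^{Q-1}.\tag{4.3}$$

*(2) There is $c_0\in(0,\frac12)$ such that for each $p\in\Omega$ some $\ell_p\in\mathcal A$ satisfies $\alpha(p,\ell_p)\le C\alpha(p)$, $|\nabla\ell_p|\le C$, and $\ell_p\approx\varrho(p)$ on $B(p,c_0\varrho(p))$.*

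*(3) There is $D\in C^\infty(\Omega)$ with $D\approx\varrho$, $|\nabla D|\le C$ and $|X_1D-1|+\varrho|\nabla^2D|\le C\alpha$.*

*Proof.* (1) Let $p=q^s$. Let $\ell_k$ attain $\beta_k=\beta(q,2^ks)$. Compare $\ell_k$ and $\ell_{k+1}$ with $h$ on $B(q,c2^ks)$. By (2.2) and (2.3),
$$|\ell_{k+1}-\ell_k|\le C(\beta_k+\beta_{k+1})\big(2^ks+d(q,\cdot)\big).$$
Thus $\int_{B(q,2^ks)}|\ell_0|\,d\mu\le C(2^ks)^Q\sum_{j=0}^k\beta_j$. On $\Sigma$ we have $d(p,\cdot)\ge c(s+d(q,\cdot))$, so
$$\alpha(q^s)\le C\sum_{k\ge0}2^{-k}\beta(q,2^ks).$$
Use Theorem 1.3 for radii below $CR$, and $\beta\le C$ for larger radii. The left side of (4.3) is then at most $C\sum_k2^{-k}(1+k)R^{Q-1}$.

(2) Let $\ell$ attain $\alpha(p)$. On $B(p,\varrho(p)/2)$ we have $h\approx\varrho(p)$, so (4.2) and (2.3) give $|\nabla\ell|\le C$. Add a constant to $\ell$ so that its mean on this ball equals that of $h$, and call the result $\ell_p$. The constant is $O(\alpha(p)\varrho(p))$, so it changes $\alpha(p,\ell)$ by $O(\alpha(p))$. Now $\ell_p(p)\approx\varrho(p)$, and the gradient bound provides $c_0$.

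(3) Take a Whitney covering of $\Omega$ by balls $B_i=B(p_i,c_0\varrho(p_i))$ of bounded overlap. Take a subordinate smooth partition of unity with $|\nabla^k\chi_i|\le C\varrho^{-k}$ for $k\le2$. Put $D=\sum\chi_i\ell_{p_i}$, so that $D\approx\varrho$.

If $z\in B_i\cap B_j$, then (4.2) and (2.3), applied at $z$, give
$$|\ell_{p_i}-\ell_{p_j}|+\varrho\,|\nabla(\ell_{p_i}-\ell_{p_j})|\le C\alpha\varrho\quad\text{at }z .$$
Now differentiate $D-\ell_{p_j}=\sum_i\chi_i(\ell_{p_i}-\ell_{p_j})$, using $X_1\ell_{p_j}=1$ and $\nabla^2\ell_{p_j}=0$. ∎

Define the field of slopes $\mathbf a=(1,X_2D,\dots,X_mD)$ on $\Omega$. It satisfies
$$1\le|\mathbf a|\le C,\qquad|\mathbf a-\nabla D|+\varrho|\nabla\mathbf a|\le C\alpha.\tag{4.4}$$

### 4.3. Stokes-type formulas

In the first formula, derivatives in $p$ are taken with $a$ fixed, and $a=\mathbf a(p)$ is substituted afterwards.

**Lemma 4.2** (Tangential directions). *Let $g\in C_0^\infty(\Omega)$, and let $v(p,a)$ be smooth for $p$ near $\operatorname{supp}g$. Put $V(p)=(|\nabla v|+|\partial_a\nabla v|)(p,\mathbf a(p))$. Then for $j\ge2$,*
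$$\Big|\int g\,(Y_j^av)\big|_{a=\mathbf a(p)}\,dp\Big|\le C\int\big(\varrho|\nabla g|+\alpha|g|\big)V\,dp .$$

*Proof.* Let $F(p)=-M_j(\mathbf a(p))(\nabla v)(p,\mathbf a(p))$. By skew symmetry and the first identity in (1.5), $(Y_j^av)|_{a=\mathbf a}=\mathbf a\cdot F$. By the second identity, the terms of $\operatorname{div}F$ with two horizontal derivatives of $v$ cancel. Hence $|F|\le CV$ and $|\operatorname{div}F|\le C|\nabla\mathbf a|V$. Now
$$\int g\,\mathbf a\cdot F=\int g(\mathbf a-\nabla D)\cdot F-\int D\,(\nabla g\cdot F+g\operatorname{div}F),$$
and (4.4) gives the result. ∎

Fix $q_0\in\Sigma$ and $0<\varepsilon<r$, and put $p_0=q_0^r$. Choose $\eta\in C_0^\infty(B(q_0,2r))$ with $0\le\eta\le1$, $\eta=1$ on $B(q_0,r)$ and $|\nabla\eta|\le C/r$. Fix a smooth nondecreasing $\kappa$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
$$\zeta=\eta\,\kappa(D/\varepsilon)\in C_0^\infty(\Omega).$$
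The set $\{D\le2\varepsilon\}\cap B(q_0,2r)$ has volume at most $C\varepsilon r^{Q-1}$. Together with (4.3), this gives
$$\int\Big(|\nabla\zeta|+\zeta\frac{\alpha^2}\varrho\Big)dp\le Cr^{Q-1}.\tag{4.5}$$

**Lemma 4.3** (The transversal direction). *There is a constant $A$ with the following property. Let $v\in C^1(\Omega\cap B(q_0,2Ar))$ satisfy $\varrho|\nabla v|\le1$ and $|v(p_0)|\le1$. Then on every line that meets $B(q_0,2r)$, with base point $q\in\Sigma$,*
$$|v(q^s)|\le C\big(1+\log(Ar/s)\big),\qquad 0<s\le Ar.\tag{4.6}$$
*Moreover,*
$$\Big|\int\zeta X_1v\,dp+\int_\Sigma\eta(q)\,v(q^\varepsilon)\,d\mu(q)\Big|\le Cr^{Q-1}.\tag{4.7}$$

*Proof.* The base points of these lines satisfy $d(q,q_0)\le Cr$. With $e=\exp X_1$,
$$d(q^{Ar},q_0^{Ar})=Ar\,\big\|e^{-1}\,\delta_{1/(Ar)}(q_0^{-1}q)\,e\big\|.$$
By continuity of conjugation, this is at most $\frac12\varrho(q_0^{Ar})$ when $A$ is large. Integration along a geodesic gives $|v(q^{Ar})-v(q_0^{Ar})|\le1$. Integration along the two lines then gives (4.6).

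Next,
$$\int\zeta X_1v=-\int v\,\kappa(D/\varepsilon)X_1\eta-\int v\eta\,X_1[\kappa(D/\varepsilon)].$$
The first term is $O(r^{Q-1})$ by (4.6). On each line, $X_1[\kappa(D/\varepsilon)]$ has integral one, is bounded by $C/\varepsilon$, and is supported where $s\approx\varepsilon$. For such $s$,
$$|(v\eta)(q^s)-v(q^\varepsilon)\eta(q)|\le C+C\frac\varepsilon r\Big(1+\log\frac{Ar}\varepsilon\Big)\le C .$$
Integrating over $q\in\Sigma\cap B(q_0,Cr)$ proves (4.7). ∎

## 5. Singular integrals on intrinsic Lipschitz graphs

### 5.1. The potential of the surface measure

If $K$ is admissible, so is $\check K(z)=K(z^{-1})$. Integrating $\nabla K$ and $\nabla\check K$ along geodesics gives the standard estimates
$$|K(z)|\le C\|z\|^{1-Q},\qquad|K(zy)-K(z)|+|K(yz)-K(z)|\le C\frac{\|y\|}{\|z\|^Q}\quad\text{if }\|y\|\le\tfrac12\|z\|.\tag{5.1}$$
So for a base point $p_0\in\Omega$, the function
$$u_K(p)=\int_\Sigma\big(K(q^{-1}p)-K(q^{-1}p_0)\big)\,d\mu(q)$$
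is smooth on $\Omega$, and $X_iu_K(p)=\int(X_iK)(q^{-1}p)\,d\mu(q)$.

**Proposition 5.1.** *We have $\varrho|\nabla u_K|\le C\alpha$ on $\Omega$. The constant depends on $K$ only through its $C^2$ norm on a fixed annulus.*

*Proof.* Fix $p$, and let $\ell=\ell_p$ have slope $a$. The ball $B'=B(p,c_0\varrho(p))$ meets neither $\Sigma$ nor $\{\ell=0\}$. Let $\theta$ be a standard cutoff supported in $B'$ and equal to one on $\frac12B'$. Put
$$k(z)=(1-\theta(z))(X_iK)(z^{-1}p).$$
Then $X_iu_K(p)=\int k\,d\mu$.

The map $z\mapsto z^{-1}p$ preserves Haar measure, and $\ell(z)=\ell(p)-a\cdot x(z^{-1}p)$. So (2.4) and Proposition 3.2 give
$$\int k(q^{-\ell(q)})\,d\mu(q)=\mathcal R_a(X_iK)(\ell(p))=0 .$$
For $z$ on the line through $q$, homogeneity and (2.1) give
$$|X_1k(z)|\le C(\varrho(p)+d(p,z))^{-Q-1}\le Cd(p,q)^{-Q-1}.$$
Therefore
$$|X_iu_K(p)|\le\int|k(q)-k(q^{-\ell(q)})|\,d\mu(q)\le C\frac{\alpha(p,\ell)}{\varrho(p)}\le C\frac{\alpha(p)}{\varrho(p)}.\qquad∎$$

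### 5.2. Boundedness

*Proof of Theorem 1.1, (i) ⇒ (ii).* Let $B=B(q_0,r)$ and $\varepsilon<r$. Take $p_0$ and $\zeta$ as in Subsection 4.3, and put $u=u_K$. By (3.1), for every slope $a$,
$$X_1u=\sum_{j\ge2}Y_j^au_{K_j^a}\quad\text{on }\Omega .$$
In particular, this holds at each point $p$ with $a=\mathbf a(p)$.

Let $\Phi(t)=\sqrt{1+t^2}$, so that $|\Phi'|\le1$ and $|\Phi''|\le1$. We apply Lemma 4.2 with $v(p,a)=u_{K_j^a}(p)$ and $g=\zeta\Phi'(u)$. Proposition 5.1, used for $K$, $K_j^a$ and $\partial_aK_j^a$ with $|a|\leq C$, gives
$$V\le C\alpha/\varrho,\qquad\varrho|\nabla g|+\alpha|g|\le\varrho|\nabla\zeta|+C\alpha\zeta .$$
By (4.5), it follows that $|\int\zeta X_1\Phi(u)|\le Cr^{Q-1}$. Lemma 4.3, applied to $\Phi(u)/C$, now yields
$$\int_B|u(q^\varepsilon)|\,d\mu(q)\le C\mu(B).\tag{5.2}$$

Let $\widetilde T_\varepsilon$ be the operator with kernel $K(q^{-1}p)\,\kappa(d(p,q)/\varepsilon)$. This is a standard kernel on $(\Sigma,d,\mu)$, uniformly in $\varepsilon$. For $p\in B\cap\Sigma$,
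$$u(p^\varepsilon)=\int_{3B}K(q^{-1}p^\varepsilon)\,d\mu-\int_{3B}K(q^{-1}p_0)\,d\mu+\int_{\Sigma\setminus3B}\big(K(q^{-1}p^\varepsilon)-K(q^{-1}p_0)\big)\,d\mu .$$
The last two terms are bounded by (5.1). The integrand of the first term differs from the kernel of $\widetilde T_\varepsilon$ by at most $C\varepsilon(\varepsilon+d(p,q))^{-Q}$. Hence $|u(p^\varepsilon)-\widetilde T_\varepsilon1_{3B}(p)|\le C$, and (5.2) gives
$$\int_B|\widetilde T_\varepsilon1_{3B}|\,d\mu\le C\mu(B).\tag{5.3}$$
For $\varepsilon\ge r$, (5.3) follows from the size bound alone. It also holds for the transpose, which corresponds to the admissible kernel $\check K$.

On $B$, the function $\widetilde T_\varepsilon1-\widetilde T_\varepsilon1_{3B}$ is constant up to a bounded error. So (5.3) bounds $\widetilde T_\varepsilon1$ in $\mathrm{BMO}(\mu)$, and likewise $\widetilde T_\varepsilon^{\,t}1$.

If $f$ is supported in $B$ and $|f|+r\operatorname{Lip}f\le1$, then $|\widetilde T_\varepsilon f-f\,\widetilde T_\varepsilon1_{3B}|\le C$ on $B$. So (5.3) also gives weak boundedness, that is, $|\langle\widetilde T_\varepsilon f,f'\rangle|\le C\mu(B)$ for any two such functions.

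The $T1$ theorem on spaces of homogeneous type ([DJS], [C]) states that an operator with a standard kernel and these three properties is $L^2$-bounded, with norm controlled by the constants involved. Hence $\|\widetilde T_\varepsilon\|\le C$. Finally, $|T_\varepsilon f-\widetilde T_\varepsilon f|$ is at most a constant times the Hardy–Littlewood maximal function of $f$. ∎

### 5.3. Necessity of the condition

Clearly (ii) implies (iii). For the remaining implication we use the main theorem of [CLY2]: *there is an intrinsic Lipschitz graph $\Sigma_0\subset\mathscr H^1$ on which the truncated Riesz transforms are not uniformly $L^2$-bounded.* We may take $\Sigma_0$ to meet every line, by the extension theorem for intrinsic Lipschitz functions (cf. [FS]). Let $\mu_0$ be its measure.

*Proof of Theorem 1.1, (iii) ⇒ (i).* Suppose that (iii) holds and that there is a homogeneous quotient map $P:\mathbb G\to\mathscr H^1$, with kernel $Z$. Choose the orthonormal basis so that $P$ annihilates $X_3,\dots,X_m$. After an automorphism of $\mathscr H^1$, the map $P$ sends $X_1,X_2$ to an orthonormal basis whose first vector is the direction of $\Sigma_0$.

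Then $P$ is $1$-Lipschitz and preserves $x_1$. So $\Sigma=P^{-1}(\Sigma_0)$ is an intrinsic Lipschitz graph. Let $\sigma$ be a continuous section of $P$. In the coordinates $z\sigma(y)$, with $z\in Z$ and $y\in\Sigma_0$, we have $d\mu=dz\,d\mu_0(y)$.

Put $P_*F(Pp)=\int_ZF(zp)\,dz$. The homogeneous dimension of $Z$ is $Q-4$, so this integral converges absolutely for $F=\Gamma$ and $F=X_j\Gamma$ when $Pp\ne0$. Test $\triangle_b\Gamma=\delta_0$ against $\theta_R\cdot(f\circ P)$ with $f\in C_0^\infty(\mathscr H^1)$, and let $R\to\infty$. This shows that $P_*\Gamma$ is the homogeneous fundamental solution on $\mathscr H^1$. Hence for $K=X_j\Gamma$, $j=1,2$, the kernels $P_*K$ are the Riesz kernels of $\mathscr H^1$.

Let $K^{\varepsilon,R}=K1_{\{\varepsilon<\|\cdot\|\le R\}}$ and $Z_t=Z\cap B(0,t)$. For bounded, compactly supported $f,g$ on $\Sigma_0$, put $f_t(z\sigma(y))=f(y)1_{Z_t}(z)$, and define $g_t$ in the same way. Conjugation preserves $dz$, and $|Z_{t-s}|/|Z_t|\to1$ for each fixed $s$. Therefore
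$$\lim_{t\to\infty}\frac{\langle(T_\varepsilon-T_R)f_t,g_t\rangle}{|Z_t|}=\iint P_*K^{\varepsilon,R}(y^{-1}y')f(y)g(y')\,d\mu_0(y)\,d\mu_0(y').$$
By (iii), the kernels $P_*K^{\varepsilon,R}$ thus define uniformly bounded operators on $L^2(\mu_0)$. A weak limit as $\varepsilon\to0$ and $R\to\infty$ is a bounded operator whose kernel off the diagonal is $P_*K$. By Cotlar's inequality [C], its truncations are uniformly bounded. This contradicts the choice of $\Sigma_0$. ∎

## 6. Harmonic measure

Let $G$ be as in Theorem 1.2. It is subharmonic, so $\omega=\triangle_bG$ is a nonnegative measure carried by $\Sigma$. We take $L$ so large that all balls used below lie in $\frac L2B$. On $\Omega\cap\frac L2B$, the Harnack inequality and the interior gradient estimate [BLU] give
$$\varrho\,|\nabla\log G|\le C.\tag{6.1}$$
The following comparison is familiar for NTA domains (cf. [CGN]). We include a proof.

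**Proposition 6.1.** *For $q\in\Sigma$, we have $\omega(B(q,r))\approx r^{Q-2}G(q^r)$. In particular, $\omega$ is doubling.*

*Proof.* By (6.1) and (4.6), $G\le C(r/h)^CG(q^r)$ on $\Omega\cap B(q,2r)$. So for a small fixed $\nu>0$,
$$\operatorname{avg}_{B(q,2r)}G^\nu\le CG(q^r)^\nu .$$
The local maximum estimate for nonnegative subsolutions holds with every positive exponent (cf. [CDG]). It gives $G\le CG(q^r)$ on $B(q,3r/2)$. Testing $\triangle_bG$ against a cutoff gives the upper bound.

For the lower bound, use the Riesz decomposition [BLU] on $B(q,r)$. It gives $G=H-U$, where $H\ge G$ is harmonic and
$$0\le U(z)\le C\int_{B(q,r)}d(z,y)^{2-Q}\,d\omega(y).$$
At $q^{-r/2}$ we have $G=0$ and $\varrho\ge cr$. By (6.1) and Harnack's inequality for $H$,
$$G(q^r)\le CG(q^{r/2})\le CH(q^{-r/2})=CU(q^{-r/2})\le Cr^{2-Q}\omega(B(q,r)).$$
Doubling follows from (6.1). ∎

*Proof of Theorem 1.2.* Let $B'=B(q_0,r)$ with $q_0\in\Sigma$, and take $\varepsilon,p_0,\eta,\zeta$ as in Subsection 4.3. Put
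$$E=D/|\mathbf a|^2,\qquad w=\log(G/E).$$
Then $E\approx\varrho$ and $\varrho|\nabla w|\le C$. Also $e^{-w}\nabla G=E\nabla\log G=E\nabla w+\nabla E$. Testing $\triangle_bG=0$ against $\zeta e^{-w}$, and using (6.1) and (4.5), we get
$$\int\zeta\big(E|\nabla w|^2+\nabla E\cdot\nabla w\big)=\int E\,\nabla\log G\cdot\nabla\zeta\le Cr^{Q-1}.\tag{6.2}$$

By (4.4), $\nabla E=\mathbf a/|\mathbf a|^2+O(\alpha)$. Moreover,
$$\frac{\mathbf a}{|\mathbf a|^2}\cdot\nabla w=X_1w+\sum_{j\ge2}\frac{\mathbf a_j}{|\mathbf a|^2}\,Y_j^{\mathbf a}w .$$
Apply Lemma 4.2 to each term of the sum, with $v=w$ and $g=\zeta\mathbf a_j/|\mathbf a|^2$. Then (6.2) becomes
$$\int\zeta E|\nabla w|^2+\int\zeta X_1w\le Cr^{Q-1}+C\int\zeta\alpha|\nabla w| .$$
The last term is at most $\int\zeta E|\nabla w|^2+C\int\zeta\alpha^2/\varrho$. So $\int\zeta X_1w\le Cr^{Q-1}$ by (4.5). Lemma 4.3 now gives
$$\int_\Sigma\eta(q)\big(w(q^\varepsilon)-w(p_0)\big)\,d\mu(q)\ge-C\mu(B').\tag{6.3}$$

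Put $k_\varepsilon(q)=\omega(B(q,\varepsilon))/\mu(B(q,\varepsilon))$ and $\bar k=\omega(B')/\mu(B')$. By Proposition 6.1, $k_\varepsilon(q)\approx e^{w(q^\varepsilon)}$ and $\bar k\approx e^{w(p_0)}$. So (6.3) says that
$$\int\eta\log(k_\varepsilon/\bar k)\,d\mu\ge-C\mu(B').$$
By Fubini's theorem and doubling, $\int_{2B'}k_\varepsilon\,d\mu\le C\omega(3B')\le C\bar k\,\mu(B')$. This controls the positive part of the logarithm, and hence also its negative part.

Let $k\mu$ be the absolutely continuous part of $\omega$. Then $k_\varepsilon\to k$ $\mu$-almost everywhere, and Fatou's lemma gives
$$\int_{B'}\log^+(\bar k/k)\,d\mu\le C\mu(B').$$
Thus $k>0$ almost everywhere, and $k\ge c\bar k$ on at least half of $B'\cap\Sigma$.

It follows that $\int_{B'}k\,d\mu\ge c\,\omega(B')$ for all the balls $B'$ considered. Differentiating with respect to the doubling measure $\omega$ gives $\omega\le Ck\mu$. Hence $\omega=k\mu$. The same lower bound for $k$ gives
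$$\operatorname{avg}_{B'\cap\Sigma}k=\bar k\le C\big(\operatorname{avg}_{B'\cap\Sigma}\sqrt k\big)^2 .$$
So $\sqrt k$ satisfies a reverse Hölder inequality with exponent $2$. By Gehring's lemma in doubling metric spaces [BB], it satisfies one with a larger exponent $2+2\varepsilon_0$, with an enlarged ball on the right side. Doubling of $\omega$ removes the enlargement. ∎

**Remark 6.1.** We do not decide whether (1.2) is necessary in Theorem 1.2, nor whether one can take $\varepsilon_0=1$ as in Euclidean space.
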